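\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lm}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\W}{\mathcal W}
\newcommand{\G}{\mathcal G}

\begin{document}
\pagestyle{plain}
\title{Determinantal torsors and the Little Shift Equivalence Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the shift equivalence class of a mixing shift of finite type of positive entropy contains only finitely many conjugacy classes. Their number is at most the product of those $k\geq 1$ for which the shift has no orbit of length $k$. Thus Williams' conjecture holds for mixing shifts with orbits of every length $k\geq 2$. In particular, a nonnegative integer matrix whose only nonzero eigenvalue is a simple eigenvalue $n$ defines a shift conjugate to the full $n$-shift, which is the Little Shift Equivalence Conjecture. The proof attaches a Grassmannian of shifts of finite type to a polynomial matrix with small negative coefficients. After passing to convergent power series, the conjugacy class so obtained is controlled by a torsor over $K_2(\Z[t]/t^K)$.
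\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $A$ be a square matrix of nonnegative integers, and let $X_A$ be the shift on the bi-infinite paths in the graph with adjacency matrix $A$. Suppose that $\det(I-tA)=1-nt$. Then $X_A$ has as many points of each period as the full shift on $n$ symbols, and all high powers of the two shifts are conjugate. The \emph{Little Shift Equivalence Conjecture} asserts that the two shifts are themselves conjugate; see Boyle's list of open problems \cite{bo}.

This is the basic case of a problem which goes back to Williams \cite{wi}. Two matrices $A,B$ are \emph{shift equivalent} if there are integer matrices $U,V$ and $\ell\geq1$ such that
$$AU=UB,\qquad VA=BV,\qquad UV=A^\ell,\qquad VU=B^\ell .$$
For primitive matrices, which define the mixing shifts, it makes no difference to require $U,V\geq0$ \cite{lm}. Williams conjectured that shift equivalence over $\Z_+$ implies conjugacy. Kim and Roush disproved this, first for reducible matrices \cite{kr92} and then for primitive ones \cite{kr99}. Wagoner \cite{wa} obtained an obstruction in $K_2(\Z[t]/t^2)$. The primitive counterexamples depend on the absence of short periodic orbits, so they say nothing about full shifts. In the positive direction, Boyle, Kim and Roush \cite{bkr} proved the analogue of the Little Conjecture for positive matrices over dense subrings of $\RR$. Over $\Z$, as far as we know, only particular examples and families had been settled, and it was not known whether a primitive shift equivalence class can contain infinitely many conjugacy classes.

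In this paper we show that missing orbits are the only source of counterexamples in the mixing case. Let $A$ be primitive with spectral radius greater than $1$, and let $o_k$ be the number of orbits of length $k$ in $X_A$. We prove that \emph{the primitive matrices shift equivalent to $A$ define at most}
$$\prod_{k:\ o_k=0}k$$
\emph{shifts up to conjugacy} (Theorem \ref{main}). The product is finite. This gives the Little Conjecture, Williams' conjecture for all matrices with strictly positive entries, and the uniqueness of the factorization of a full shift into direct primes, which is asked for in \cite{me}. When some lengths are missing we do not determine the exact number of classes, nor do we decide conjugacy.

Our method resembles the scheme by which Previdi \cite{pre}, extending Kapranov \cite{ka}, attaches a determinantal torsor to a generalized Tate space. There, an infinite object has a Sato Grassmannian of lattices, and any two lattices can be compared through a third. Finite data are transported along these comparisons. The ambiguity which remains is a torsor over a $K$-theoretic group, and automorphisms of the object act on it. Here the infinite object is a graph with exponentially many long edges. A polynomial matrix close to it may have negative coefficients, and a lattice is a way of realizing them by forbidden words. All lattices give the same shift. An algebraic equivalence with the infinite graph therefore determines a conjugacy class, and we show that this class depends only on an orientation and on the action of the equivalence on a torsor over $K_2(\Z[t]/t^K)$. The generators of that group correspond to rotations of periodic orbits.

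Several tools come from earlier work. Polynomial presentations and their elementary moves are from \cite{krw,bw}, and the use of $K_2$ of truncated polynomials is due to Wagoner \cite{wa}. The exchange of non-overlapping words is the marker method (see \cite{blr}), and the minus sign attached to a forbidden word is that of the cluster method \cite{gj}. The matching of loop series in section \ref{positive} adapts the loop removal of Boyle, Buzzi and G\'omez \cite{bbg}; see also \cite{kor}. Rings of convergent integral series were studied by Harbater \cite{ha}, and section \ref{congruence} is patterned on the congruence subgroup problem \cite{bms}.

\section{Presentations and Steinberg groups}

\subsection{Generalities on presentations}
Put $R=\Z[t]$ and $R_K=R/t^K$. Inequalities between series, or matrices of series, are meant coefficient by coefficient. The matrix units are denoted by $e_{ij}$.

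A \emph{presentation} is a square matrix $P\geq 0$ over $R$ with $P(0)$ nilpotent. We view it as a graph with one edge $i\to j$ of length $k$ for each monomial $t^k$ of $P_{ij}$, counted with multiplicity. A point of $X_P$ is a bi-infinite path together with integer times of passage through its vertices, where each edge takes a time equal to its length. Translation of time makes $X_P$ a shift of finite type. For $P=tA$ it is $X_A$. If $X_P$ has $o_k$ orbits of length $k$, then
$$\det(I-P)=\prod_k(1-t^k)^{o_k}.$$
We refer to \cite{bw,lm} for this formalism.

Let $e\colon i\to j$ be an edge of length $k$, with $i\neq j$. To \emph{expand} $e$ is to replace it by the composite edges $[ee']$, where $e'$ runs over the edges leaving $j$. The new presentation is given by
$$I-P'=(I+t^ke_{ij})(I-P).$$
Merging each occurrence of $e$ with its successor is a conjugacy $X_P\cong X_{P'}$. Multiplication on the right similarly expands $e$ \emph{backwards}. A vertex without loops can be \emph{eliminated}: expand all edges entering it, and then expand backwards all edges leaving it. The vertex is then isolated.

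\begin{lm}\label{se}
If $A$ and $B$ are shift equivalent then, for large $N$, the $N\times N$ matrices $(I-tA)\oplus I$ and $(I-tB)\oplus I$ are related by elementary row and column operations over $R$.
\end{lm}
\begin{proof}
Shift equivalent integer matrices are joined by a chain of steps $UV\mapsto VU$ with $U,V$ over $\Z$ (Effros, Williams; see \cite{bh}). The matrix $\left(\begin{smallmatrix}I&-tU\\-V&I\end{smallmatrix}\right)$ is elementarily equivalent both to $(I-tUV)\oplus I$ and to $I\oplus(I-tVU)$. Blocks can be exchanged by conjugating with a signed permutation matrix of determinant $1$.
\end{proof}

\subsection{Convergent series}
Fix $0<r<1$. Let $\OO_\RR$ be the Banach algebra of real series with $\|\sum a_kt^k\|=\sum|a_k|r^k<\infty$, and let $\OO$ be the closed subring of series with integer coefficients. The ring $R$ is dense in $\OO$, and $\OO/t^K=R_K$. We shall use three elementary facts.
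\begin{itemize}
\item If $a\in\OO$ and $\|a\|<r^k$, then $t^k$ divides $a$.
\item Hence a small element $a$ of $\OO$, or of $R$, is a product in the same ring of two elements of norm $O(\|a\|^{1/2})$, one of them a power of $t$.
\item By rounding coefficients, every element of $t^K\OO_\RR$ lies within $r^K/(1-r)$ of $t^K\OO$.
\end{itemize}
The norm of a matrix is the sum of the norms of its entries. On invertible matrices we use the left invariant metric
$$d(g,h)=\log\bigl(1+\max(\|g^{-1}h-I\|,\|h^{-1}g-I\|)\bigr).$$

\subsection{Steinberg groups}
For a commutative ring $S$, let $\St_N(S)$ be the Steinberg group, with generators $x_{ij}(a)$. Let $K_2(N,S)$ be the kernel of its map to $\SL_N(S)$. We omit $N$ for the stable groups. As in \cite{mi}, put
$$w_{ij}(g)=x_{ij}(g)x_{ji}(-g^{-1})x_{ij}(g),\qquad h_{ij}(g)=w_{ij}(g)w_{ij}(-1).$$
When $g=1-ab$ is a unit, the Dennis--Stein symbol is the element of $K_2$ given by
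\begin{equation}\label{ds}
\langle a,b\rangle=x_{21}(-b/g)\,x_{12}(-a)\,x_{21}(b)\,x_{12}(a/g)\,h_{12}(g)^{-1}.
\end{equation}
We use the following known results.
\begin{enumerate}
\item[(K1)] For $N\geq4$, the group $K_2(N,S)$ is central in $\St_N(S)$ \cite{vdk2}.
\item[(K2)] If $S$ is noetherian of dimension $\leq1$ and $N\geq4$, then $K_2(N,S)\to K_2(S)$ is an isomorphism \cite{vdk1}.
\item[(K3)] For a nilpotent ideal $J$, the kernel of $K_2(S)\to K_2(S/J)$ is generated by the symbols $\langle a,b\rangle$ with $a\in J$. Whenever the symbols are defined, $\langle a,b\rangle=\langle b,a\rangle^{-1}$ and
$$\langle a,b\rangle\langle a,c\rangle=\langle a,b+c-abc\rangle,\qquad \langle a,bc\rangle=\langle ab,c\rangle\langle ca,b\rangle .$$
See \cite[III.5.11]{we}.
\end{enumerate}
For $k\geq2$ put $\gamma_k=\langle t,t^{k-1}\rangle$. This is defined over $\OO$ and over each $R_K$.

\begin{lm}\label{generators}
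In $K_2(R_K)$ we have $\gamma_k^k=1$. For $1\leq K\leq K'$, the kernel of $K_2(R_{K'})\to K_2(R_K)$ is generated by the $\gamma_k$ with $K<k\leq K'$.
\end{lm}
\begin{proof}
The last relation in (K3) gives $\langle a,1\rangle=1$. By induction it also gives $\langle t^{k-j},t^j\rangle=\langle t^{k-1},t\rangle^j$, and we take $j=k$.

For the second claim it suffices to treat $K'=K+1$. The ideal $(t^K)=\Z t^K$ has square zero, so $\langle a,b\rangle$ is additive in $a\in(t^K)$. Thus the kernel is generated by the $\langle t^K,b\rangle$. The law $b+c-t^Kbc$ is ordinary addition on the ideal $(t)$, and also modulo $(t)$. So it is enough to let $b$ run over $1,t,\dots,t^K$. The last relation in (K3) shows that $\langle t^K,t^j\rangle=1$ for $j\geq2$. Only $\langle t^K,t\rangle=\gamma_{K+1}^{-1}$ remains.
\end{proof}

\subsection{Small words}
Let $S$ be $R$ or $\OO$, and let $N\geq3$. Denote by $\W_\epsilon(S)$ the set of elements of $\St_N(S)$ which can be written as a word whose initial segments all have matrices at distance less than $\epsilon$ from $I$. Each letter of such a word is within $2\epsilon$ of $I$. We have $\W_\epsilon\W_{\epsilon'}\subset\W_{\epsilon+\epsilon'}$ and $\W_\epsilon^{-1}\subset\W_{2\epsilon}$.

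A sequence in $\St_N(S)$ is \emph{null} if it eventually lies in every $\W_\epsilon(S)$. It \emph{approximates} $w\in\St_N(\OO)$ if it is given by words with a fixed pattern of indices, whose entries converge to the entries of a word for $w$.

\begin{lm}\label{small}
Let $\epsilon>0$ and $C>0$.
\begin{enumerate}
\item There is $\epsilon'>0$ such that $x_{ij}(b)\W_{\epsilon'}(S)x_{ij}(-b)\subset\W_\epsilon(S)$ for all $b\in S$ with $\|b\|\leq C$.
\item Every $g\in\SL_N(\OO)$ close enough to $I$ has a lift in $\W_\epsilon(\OO)$.
\item If $(w_n)$ and $(w'_n)$ approximate the same element, then $(w'_nw_n^{-1})$ is null.
\end{enumerate}
\end{lm}
\begin{proof}
(1) By the Steinberg relations, the conjugate of a small letter is a product of at most two small letters, unless the letter is $x_{ji}(a)$. In that case write $a=a'a''$ with both factors small, and use $x_{ji}(a)=[x_{jl}(a'),x_{li}(a'')]$. Thus each letter becomes at most eight small letters. The initial segments of the new word are close to conjugates of the old ones.

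(2) Gaussian elimination writes $g$ as a bounded product of small elementary matrices and of matrices $\diag(g',g'^{-1})$ with $g'$ near $1$. Write $g'=1-ab$ with $a,b$ small. The first four letters of \eqref{ds} lift $\diag(g',g'^{-1})$.

(3) Consider the group generated by the sequences $(x_{ij}(a_n))$, where $a_n\in S$ converges in $\OO$. By (1), its null sequences form a normal subgroup. In the quotient, the class of $(x_{ij}(a_n))$ depends only on $\lim a_n$, and these classes satisfy the Steinberg relations over $\OO$. So they define a homomorphism from $\St_N(\OO)$ to the quotient.
\end{proof}

We write $\G(S)=\St_N(S)\times\St_N(S)$. A pair $\varphi=(\hat U,\hat V)$ with images $U,V$ acts on matrices by $\varphi M=UMV^{-1}$. The terms ``null'' and ``approximates'' apply to pairs componentwise.

\section{Grassmannians of signed matrices}

\subsection{Markings}
Number the vertices $0,\dots,N-1$. A \emph{marking} is a finite graph whose edges have positive length and are of three distinct kinds:
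\begin{itemize}
\item a \emph{core} of loops at $0$, whose lengths have greatest common divisor $1$ and whose generating polynomial $c$ satisfies $c(r)>1$;
\item for each vertex $i$, an \emph{initial marker} $\alpha_i\colon i\to0$;
\item for each vertex $j$, a \emph{final marker} $\omega_j\colon0\to j$.
\end{itemize}
Let $\Phi$ be its matrix. A \emph{marked word} is a path which consists of an initial marker, any number of core loops, and a final marker. The marked words from $i$ to $j$ have generating series
$$\Omega_{ij}=t^{|\alpha_i|+|\omega_j|}/(1-c).$$
By the renewal theorem, the coefficient of $t^k$ in $\Omega_{ij}$ exceeds $r^{-k}$ for all large $k$. Hence there is $\epsilon_{ij}>0$, depending only on $r$, $c$, $|\alpha_i|$ and $|\omega_j|$, such that
\begin{equation}\label{capacity}
a\in R,\quad \|a\|<\epsilon_{ij}\quad\Longrightarrow\quad a\leq\Omega_{ij}.
\end{equation}

Call a set of paths \emph{non-overlapping} if two distinct occurrences of its members in a path never share an edge. The marked words are non-overlapping, because each edge of an occurrence determines the markers at its two ends. For a presentation $G$ and a finite set of paths $W$, let $X(G,W)\subset X_G$ consist of the points in which no member of $W$ occurs. Let $[W]$ be the matrix which counts the members of $W$ by endpoints and length.

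\begin{lm}\label{swap}
If $W\cup W'$ is non-overlapping and $[W]=[W']$, then $X(G,W)\cong X(G,W')$.
\end{lm}
\begin{proof}
Choose a permutation $\tau$ of $W\cup W'$ which preserves endpoints and lengths and takes $W$ to $W'$. In a point of $X_G$, replace each occurrence of a member $w$ by $\tau(w)$. This creates no further occurrences. Indeed, such an occurrence could not share an edge with a replaced one, so it would have been present before. Thus we get an automorphism of $X_G$, with inverse defined by $\tau^{-1}$. It takes $X(G,W)$ onto $X(G,W')$.
\end{proof}

\subsection{Lattices}
Fix a marking. Let $P$ be a matrix over $tR$, not necessarily nonnegative.

\begin{definition}
A \emph{lattice} for $P$ is a pair $(G,W)$, where $G$ is a presentation containing the marking, $W$ is a finite set of marked words, and $P=G-[W]$. The \emph{Grassmannian} $\Gamma(P)$ is the set of all lattices for $P$.
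\end{definition}

Thus $\Gamma(P)$ is nonempty exactly when $P\geq\Phi-\Omega$.

\begin{theorem}\label{grass}
The shifts $X(G,W)$, for $(G,W)\in\Gamma(P)$, are all conjugate.
\end{theorem}
\begin{proof}
For fixed $G$ this is Lemma \ref{swap}. Next, enlarge $(G,W)$ by a new edge $e$ and a new marked word $w$ with the same endpoints and length. Since $e$ is not in the marking, $W\cup\{w,e\}$ is non-overlapping. Hence
$$X(G\cup\{e\},W\cup\{w\})\cong X(G\cup\{e\},W\cup\{e\})=X(G,W).$$
Finally, let $(G,W)$ and $(G',W')$ be lattices. Then
$$\max(G,G')-P=\max([W],[W'])\leq\Omega.$$
So both can be enlarged, one step at a time, to lattices with matrix $\max(G,G')$.
\end{proof}

We denote this conjugacy class by $\pi(I-P)$. If $P\geq\Phi$, it is the class of $X_P$.

\begin{prop}\label{move}
Let $I-P'=(I+t^ke_{ij})(I-P)$, where $i\neq j$ and $k\geq1$. Put $E=\max(0,\Phi+t^ke_{ij}-P)$. If $(I+t^ke_{ij})E\leq\Omega$, then $\pi(I-P)$ and $\pi(I-P')$ are defined and equal. The same holds with the multiplications on the right.
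\end{prop}
\begin{proof}
Take a lattice $(G,W)$ for $P$ with $[W]=E$. Then $G$ has an edge $e\colon i\to j$ of length $k$ outside the marking. Let $G'$ be obtained by expanding $e$. The conjugacy $X_G\cong X_{G'}$ takes $X(G,W)$ onto $X(G',W\cup W_e)$. Here $W_e$ consists of the words of $W$ beginning with $\alpha_j$, with $\alpha_j$ replaced by $[e\alpha_j]$. We have
$$[W\cup W_e]=(I+t^ke_{ij})E,\qquad P'=G'-[W\cup W_e].$$
The edge $[e\alpha_j]$ behaves as one more initial marker, so $W_e$ together with the marked words is non-overlapping. By hypothesis and Lemma \ref{swap}, we may replace $W\cup W_e$ by a set of marked words with the same matrix. This gives a lattice for $P'$. The other case is symmetric.
\end{proof}

\subsection{Stars and framings}
A nonnegative matrix over $\OO$ can be viewed as a graph with possibly infinitely many edges.

\begin{definition}
A \emph{star} is a matrix $P\geq0$ over $t\OO$ whose nonzero entries are among
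$$a=P_{00},\qquad u_s=P_{0s},\qquad v_s=P_{s0},\qquad h_s=P_{ss}\qquad(s\neq0),$$
with $h_s(r)<1$. The vertex $0$ is the \emph{centre}. Every other vertex is required to be either isolated, or a \emph{satellite}, meaning that $u_s,v_s\neq0$. A \emph{marked star} is a star together with a marking $\Phi\leq P$.
\end{definition}

Fix a marked star $P$ with $N\geq5$ vertices, and put $L=I-P$.

\begin{prop}\label{stable}
Let $L_n\to L$ be a sequence of matrices over $R$.
\begin{enumerate}
\item There is $\epsilon>0$, depending only on the marked star, such that $\pi(\varphi_nL_n)=\pi(L_n)$ for large $n$ whenever $\varphi_n\in\W_\epsilon(R)\times\W_\epsilon(R)$.
\item Suppose that $h_1=h_2=h_3=0$ and that $v_1,v_2,v_3$ are monomials. There is $\epsilon_0>0$, depending only on the $\epsilon_{ij}$ with $i,j\leq3$, with the following property. The same equality holds for $\varphi_n=(w_n,1)$ whenever $w_n$ lies in the set $\W_{\epsilon_0}(R)$ of the group $\St_3(R)$ on the indices $1,2,3$.
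\end{enumerate}
\end{prop}
\begin{proof}
Split each letter into letters with entries $\pm t^k$, and apply these one at a time. A step with entry $-t^k$ is the inverse of a step with entry $t^k$.

In case (1), all intermediate matrices are within $O(\epsilon)$ of $L$ for large $n$, and $\|t^k\|=O(\epsilon)$. Since $P\geq\Phi$, the matrix $E$ of Proposition \ref{move} has norm $O(\epsilon)$. So that proposition applies at every step, by \eqref{capacity}.

In case (2), rows $1,2,3$ of $L$ have norm at most $2$ and vanish outside the columns $0,\dots,3$. Hence the entries of $(I+t^ke_{ij})E$ with both indices at most $3$ have norm $O(\epsilon_0)$, with an absolute constant. The other entries tend to $0$ with $n$, uniformly over all steps. Again \eqref{capacity} applies.
\end{proof}

\begin{definition}
Let $M$ be an $N\times N$ matrix over $R$. A \emph{framing} of $M$ is an element $\varphi\in\G(\OO)$ with $\varphi M=L$. Its \emph{class} $\Pi(M,\varphi)$ is the value of $\pi(\varphi_nM)$ for large $n$, where $\varphi_n\in\G(R)$ approximates $\varphi$.
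\end{definition}

By Lemma \ref{small}(3) and Proposition \ref{stable}(1), any two approximating sequences give the same value for large $n$. Comparing a sequence with its subsequences, we see that this value is eventually constant. So $\Pi$ is well defined. It has the following two properties. First, by definition,
\begin{equation}\label{poly}
\Pi(M,\varphi\chi)=\Pi(\chi M,\varphi)\qquad\text{for }\chi\in\G(R).
\end{equation}
Second, with $\epsilon$ as in Proposition \ref{stable}(1),
\begin{equation}\label{local}
\Pi(M,\sigma\varphi)=\Pi(M,\varphi)\qquad\text{if }\sigma\in\W_\epsilon(\OO)^2\text{ and }\sigma L=L .
\end{equation}
Indeed, close approximations to a word in $\W_\epsilon(\OO)$ lie in $\W_\epsilon(R)$.

\section{The determinantal torsor}

We now assume that $\delta=\det L$ is a polynomial with exactly one zero $t_0$ in the disc $|t|\leq r$, and that this zero is simple and satisfies $0<t_0<r$.

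\subsection{The torsor and the orientation}
Let $M$ be an $N\times N$ matrix over $\OO$ with determinant $\delta$. Since $\delta(0)=1$, the matrix $M\oplus\delta^{-1}$ defines an element of $\SL_{N+1}(R_K)$. It is a product of elementary matrices, because $R_K$ is a nilpotent extension of $\Z$.

\begin{definition}
The \emph{determinantal torsor} $\Det_K(M)$ is the $K_2(R_K)$-torsor of all lifts of $M\oplus\delta^{-1}$ to $\St(R_K)$.
\end{definition}

An element $\varphi=(\hat U,\hat V)$ of $\G(\OO)$ gives an isomorphism of torsors
$$\Det_K(M)\to\Det_K(\varphi M),\qquad \hat M\mapsto\hat U\hat M\hat V^{-1}.$$
So an element $\sigma$ of the stabilizer of $M$ acts on $\Det_K(M)$ by some $\kappa_K(\sigma)\in K_2(R_K)$. For $z\in K_2(N,\OO)$, the element $\kappa_K(z,1)$ is the image of $z$.

The left kernel of $M(t_0)$ is a real line. If $\sigma=(\hat U,\hat V)$ fixes $M$, then $U(t_0)$ acts on this line by a scalar, whose sign we denote by $\sgn(\sigma)$. Both $\kappa_K$ and $\sgn$ are homomorphisms. Both are unchanged when $M$ and $\sigma$ are transported by an element of $\G(\OO)$.

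\subsection{A congruence property}\label{congruence}
Let $\SL_N(\OO,t^K)$ and $\SL_N(\OO_\RR,t^K)$ be the groups of matrices of determinant $1$ congruent to $I$ modulo $t^K$. The second group is contractible, by the homotopy $g(t)\mapsto g(\tau t)$ with $0\leq\tau\leq1$. This homotopy does not increase the distance to $I$. We transfer its topological consequences to the first group by the next lemma.

\begin{lm}\label{dense}
Let $\mathbb G$ be a path connected group with a left invariant metric, and let $\Lambda$ be a subgroup. Suppose that every point within $2\theta$ of $1$ is within $\theta$ of $\Lambda$.
\begin{enumerate}
\item Every point of $\mathbb G$ is within $\theta$ of $\Lambda$, and $\Lambda$ is generated by its elements within $3\theta$ of $1$.
\item Suppose also that $\mathbb G$ is simply connected, and that its balls about $1$ are path connected. Let $\eta\geq3\theta$. Let $s$ be a map from the $3\eta$-ball of $\Lambda$ to a group, such that $s(gh)=s(g)s(h)$ whenever $g,h,gh$ lie in that ball. Then some homomorphism on $\Lambda$ agrees with $s$ on the $\eta$-ball.
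\end{enumerate}
\end{lm}
\begin{proof}
(1) Subdivide a path starting at $1$ into steps shorter than $\theta$. By left invariance and induction, each point of the subdivision is within $\theta$ of an element of $\Lambda$. Successive such elements are within $3\theta$ of each other.

(2) By (1), it suffices to show that $g_1\cdots g_m=1$ implies $s(g_1)\cdots s(g_m)=1$ for $g_i$ in the $\eta$-ball. Join each partial product to the next by a path within $\eta$ of the former. Fill the resulting loop by a disc, triangulated with mesh less than $\theta$. Assign to each boundary vertex $p$ the last partial product $\lambda_p$ reached so far. Assign to each interior vertex $p$ an element $\lambda_p\in\Lambda$ within $\theta$ of it. The labels $s(\lambda_p^{-1}\lambda_q)$ of the edges are defined, and their product around each triangle is $1$. So their product around the boundary is $1$.
\end{proof}

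For $\mathbb G=\SL_N(\OO_\RR,t^K)$ and $\Lambda=\SL_N(\OO,t^K)$, the hypotheses hold for large $K$ with $\theta=Cr^K$, where $C$ does not depend on $K$. To see this, factor a matrix near $I$ into lower unitriangular, diagonal and upper unitriangular matrices. Round all their entries except the last dional one, and choose that one to make the determinant $1$. The rounded diagonal entries are near $1$, so they are units of $\OO$.

\begin{prop}\label{csp}
For every $\epsilon>0$ there is $K$ such that the kernel of $K_2(N,\OO)\to\St_N(R_K)$ lies in the subgroup $Z$ generated by $K_2(N,\OO)\cap\W_\epsilon(\OO)$.
\end{prop}
\begin{proof}
By (K1) we can form the group $\St_N(\OO)/Z$. For $g\in\SL_N(\OO)$ near $I$, let $s(g)$ be the class of a lift of $g$ in $\W_{\epsilon/4}(\OO)$. Such lifts exist by Lemma \ref{small}(2). Since $\W_{\epsilon/4}\W_{\epsilon/4}\W_{\epsilon/4}^{-1}\subset\W_\epsilon$, the map $s$ is well defined and multiplicative on a ball, of radius $3\eta$ say. By Lemma \ref{dense}(2), for large $K$ its restriction to the $\eta$-ball extends to a homomorphism
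$$s\colon\SL_N(\OO,t^K)\to\St_N(\OO)/Z,$$
which lifts the inclusion.

Let $x$ be one of the finitely many elements $x_{ij}(\pm1)$, $x_{ij}(\pm t)$, which generate $\St_N(R)$. By Lemma \ref{small}(1) and (2), we have $s(xgx^{-1})=xs(g)x^{-1}$ for $g$ in a ball which does not depend on $K$. For large $K$, these $g$ generate $\SL_N(\OO,t^K)$ by Lemma \ref{dense}(1). So $\St_N(R)$ normalizes the image of $s$.

Every element of $t^K\OO$ is a finite sum of elements of $t^K\OO$ of norm at most $r^K$. Hence, for large $K$, the image of $s$ contains $x_{ij}(a)$ for all $a\in t^K\OO$. These elements and $\St_N(R)$ generate $\St_N(\OO)$, so the image of $s$ is normal. It therefore contains the normal closure of the $x_{ij}(t^K\OO)$, which is the kernel of the map to $\St_N(R_K)$. If an element of this kernel lies in $K_2(N,\OO)$, its class must be $s(I)=1$.
\end{proof}

Let $\mathcal P_K$ be the group of those $U\in\SL_N(\OO,t^K)$ for which $U(t_0)$ acts on the left kernel of $L(t_0)$ by a positive scalar.

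\begin{prop}\label{parabolic}
If $U\in\mathcal P_K$, then $L^{-1}UL\in\SL_N(\OO)$. For every $\eta>0$ and all large $K$, the group $\mathcal P_K$ is generated by elements $U$ such that both $U$ and $L^{-1}UL$ are within $\eta$ of $I$.
\end{prop}
\begin{proof}
The $1-h_s$ are units of $\OO$. So after a fixed change of bases over $\OO$ we may assume that $L=\diag(\delta,1,\dots,1)$. The condition on $U$ becomes
$$U_{00}(t_0)>0,\qquad U_{0j}(t_0)=0\quad(j\neq0).$$
Division by $t-t_0$ is a bounded operator on the ideal of $\OO_\RR$ of series vanishing at $t_0$, because $t_0<r$. Also $\delta/(t-t_0)$ is a unit of $\OO_\RR$. Hence division by $\delta$ is bounded on this ideal. It preserves integrality, since $\delta(0)=1$. This proves the first claim, and shows that $\|L^{-1}UL-I\|=O(\|U-I\|)$ uniformly in $K$.

Let $\mathbb G\subset\SL_N(\OO_\RR,t^K)$ be defined by the same conditions. Through evaluation at $t_0$, the group $\SL_N(\OO_\RR,t^K)$ acts transitively on the sphere $S^{N-1}$ of rays of row vectors. The orbit map has local sections, given by products of elementary matrices with entries in $\RR t^K$. So it is a fibre bundle with fibre $\mathbb G$. The total space is contractible and the base is simply connected. Therefore $\mathbb G$ is path connected.

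The rounding argument above applies to $\mathcal P_K\subset\mathbb G$, with one change: we divide the off-diagonal entries in row $0$ of the upper triangular factor by $\delta$, round them, and multiply by $\delta$ again. Now apply Lemma \ref{dense}(1).
\end{proof}

\subsection{The torsor determines the class}

\begin{theorem}\label{torsor}
There is $K'$ with the following property. Let $M$ be a matrix over $R$ whose $j$-th row and column are those of $I$, for some $j$. Let $\varphi,\psi$ be framings of $M$ such that
$$\sgn(\psi\varphi^{-1})=1,\qquad\kappa_{K'}(\psi\varphi^{-1})=1.$$
Then $\Pi(M,\varphi)=\Pi(M,\psi)$. Every larger $K'$ has the same property.
\end{theorem}
\begin{proof}
Take $\epsilon$ as in \eqref{local}, and $K$ as in Proposition \ref{csp}. Choose $\epsilon'\leq\epsilon$ so small that all letters of the words defining $\W_{\epsilon'}(\OO)$ are trivial modulo $t^K$. Choose $\eta$ such that the matrices in $\SL_N(\OO)$ within $\eta$ of $I$ lift to $\W_{\epsilon'}(\OO)$. Let $K'\geq K$ be large enough for Proposition \ref{parabolic}.

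Suppose first that $\sigma=\psi\varphi^{-1}=(\hat U,\hat V)$ is trivial in $\G(R_{K'})$. Then $U\in\mathcal P_{K'}$ and $V=L^{-1}UL$. So $\sigma$ is a product of elements of $\W_{\epsilon'}(\OO)^2$ fixing $L$, their inverses, and a pair $(z,z')$ of elements of $K_2(N,\OO)$. Both $z$ and $z'$ are trivial modulo $t^K$, so they lie in $Z$. By \eqref{local}, none of these factors changes $\Pi$.

In general, put $\tau=\varphi^{-1}\psi$. It fixes $M$ and has trivial $\sgn$ and $\kappa_{K'}$. Let $e_j$ be the $j$-th basis vector, and let $y$ be a column vector over $R$ with $y_j=0$. The pairs
$$(I+My\,e_j^T,\ I+y\,e_j^T),\qquad(I+e_jy^T,\ I+e_jy^TM)$$
fix $M$. Lift them to $\G(R)$ using the commuting generators $x_{ij}$, respectively $x_{ji}$, with $i\neq j$.

These lifts have $\sgn=1$, since their first components fix the left kernel of $M(t_0)$ pointwise. They also have $\kappa_{K'}=1$. Indeed, an element $\hat M\in\Det_{K'}(M)$ can be written without the index $j$. By the Steinberg relations, conjugation by $\hat M$ then acts on the column and row subgroups at $j$ just as it acts on their matrices.

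Since $M$ is invertible modulo $t^{K'}$, the first components of these lifts generate $\St_N(R_{K'})$. Choose a product $\chi$ of them whose first component agrees with that of $\tau$ modulo $t^{K'}$. As $\kappa_{K'}(\chi)=\kappa_{K'}(\tau)$, the second components agree in $\St(R_{K'})$. By (K2) they agree in $\St_N(R_{K'})$. The first case now applies to $\varphi$ and $\psi\chi^{-1}$, and \eqref{poly} gives $\Pi(M,\psi\chi^{-1})=\Pi(M,\psi)$.
\end{proof}

\section{Positive framings}\label{positive}

We now construct framings whose class is a given shift, and compute how they can act on the determinantal torsor.

\subsection{Limits of presentations}
Let $M=(I-tA)\oplus I$. Say that a matrix $P\geq0$ over $\OO$ is a \emph{limit of $A$ through} $\varphi\in\G(\OO)$ if $\varphi M=I-P$, and $\varphi$ has an approximating sequence $\varphi_n\in\G(R)$ such that
$$\varphi_nM=I-P_n,\qquad P_n\text{ is a presentation},\qquad X_{P_n}\cong X_A.$$
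If $P$ is a marked star, then $P_n\geq\Phi$ for large $n$. Hence $\Pi(M,\varphi)$ is the class of $X_A$.

We keep a supply of \emph{spare} vertices, which are isolated in all the $P_n$. Vertices can be renumbered by conjugating with a permutation matrix, with a sign at a spare vertex if necessary. Choose integers $m_n\to\infty$ with $P_n\equiv P$ modulo $t^{m_n}$. The following two operations on non-spare vertices, and their transposes, produce new limits of $A$.

\emph{Expansion.} Let $y\geq0$ be in $\OO$, with $P_{ij}-y(1-P_{jj})\geq0$. Multiply $I-P$ on the left by $I+ye_{ij}$. For $P_n$, use the terms of $y$ of degree less than $m_n$, in increasing order of degree. Each of them expands an edge which is present. Taking $y=P_{ij}/(1-P_{jj})$, when $P_{jj}(r)<1$, \emph{clears} the entry $(i,j)$.

\emph{Redirection.} Let $z$ be spare, let $d\geq0$, and let $y\geq0$ be a column over $\OO$ with $t^dy_i\leq P_{ij}$ for all $i$. Add an edge $z\to j$ of length $d$, and replace the edges $t^dy_i$ from $i$ to $j$ by edges $y_i$ from $i$ to $z$. For $P_n$, use truncations of $y$. This is the inverse of the elimination of $z$.

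\subsection{Operations on stars}
The \emph{return series} of a star is
$$f=a+\sum_s u_sv_s/(1-h_s),\qquad\text{so that}\qquad\det(I-P)=(1-f)\prod_s(1-h_s).$$
The next three operations are composites of the preceding ones.

\emph{Shrinking.} Let $u'\geq0$ be nonzero, with $y=(u_s-u')/(1-h_s)\geq0$. Expansion by $y$ replaces $u_s$ by $u'$ and adds $yv_s$ to $a$. It does not change $f$ or the $h_s$. We may take for $u'$ any monomial occurring in $u_s/(1-h_s)$. If that series is not a polynomial, we may instead take for $y$ its truncation below any degree $T$. Then $t^T$ divides $u'$, and $u'/(1-h_s)$ has the same terms as before in degrees at least $T$. We call this \emph{pushing} $u_s$. The same applies to $v_s$.

\emph{Splitting a satellite.} Let $t^k\leq h_s$ and $t^k\neq h_s$. Redirect the loops $h_s-t^k$ to a spare vertex $z$, with $d=0$. Clear the entry $(z,s)$ by a row operation and $(s,z)$ by a column operation. Now $s$ has the single loop $t^k$, and $z$ is a satellite with
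$$h_z=(h_s-t^k)/(1-t^k),\qquad u_z=u_sh_z,\qquad v_z=v_s/(1-t^k).$$

\emph{Hiding loops.} Let $0\leq h\leq a$, with $h\neq0$, $h\neq a$ and $h(r)<1$. Redirect to a spare vertex, with $d=0$, all edges entering the centre except the loops $h$. Take this vertex as the new centre. Clear the edges from the old centre to the satellites by column operations. This multiplies each $u_s$ by $1/(1-h)$. The old centre now has loops $h$, entrance $1$ and exit $a-h$. Shrink its entrance to a monomial $t^\ell$ of $h$. We obtain a star with one more satellite, whose loops are $h$. The loops at its centre are
\begin{equation}\label{hide}
(a-h)\,\frac{1-t^\ell}{1-h}\ \geq\ a-h,
\end{equation}
and its return series is $(f-h)/(1-h)$. The transposed operation multiplies the $v_s$ by $1/(1-h)$ instead.

\subsection{Rotating an orbit}
Let $s$ be a satellite with $h_s=t^k$, $k\geq2$, and let $t^2$ divide $v_s$. The \emph{delay} at $s$ replaces $(u_s,v_s)$ by $(tu_s,v_s/t)$. It is carried out, on $P$ and on each $P_n$, as follows. Insert a spare vertex $z$ after the first unit of length of all edges leaving $s$, by a transposed redirection. Eliminate $s$. Then give $z$ the name $s$ by conjugating with $w_{sz}(1)$. The result is again a limit of $A$, with the same spare vertices.

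\begin{lm}\label{delay}
Suppose that $t^K$ divides all $u_{s'}$, all $v_{s'}$, and $v_s/t$. Then the delay at $s$ does not change $I-P$ modulo $t^K$, and it acts on $\Det_K(I-P)$ by $\gamma_k^{-1}$.
\end{lm}
\begin{proof}
Modulo $t^K$ the matrix $I-P$ is diagonal. Write $1,2$ for the indices $s,z$, and put $p=t^{k-1}$, $g=1-tp$ and $w=w_{12}$. The diagonal entries at $1,2$ are $g,1$. Modulo $t^K$, the delay multiplies on the left by
$$w(1)\,x_{21}(p)\,x_{12}(-t)$$
and on the right by $x_{21}(-p)\,x_{12}(t)\,w(-1)$. Conjugation by a lift of the diagonal matrix sends $x_{12}(b)$ to $x_{12}(gb)$ and $x_{21}(b)$ to $x_{21}(b/g)$. So the delay acts by the central element
$$w(1)\,x_{21}(p)\,x_{12}(-t)\,x_{21}(-p/g)\,x_{12}(gt)\,w(-g).$$
Move the first factor to the end. We have
$$w(-g)w(1)=w(1)w(-1/g)=h_{12}(1/g)^{-1}.$$
Comparison with \eqref{ds} shows that the element is $\langle t,-p/g\rangle$. By (K3) this equals $\langle t,p\rangle^{-1}$.
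\end{proof}

\subsection{A common star}

\begin{theorem}\label{common}
Let $A_1,\dots,A_q$ be primitive matrices with the same polynomial $\delta=\det(I-tA_i)=\prod(1-t^k)^{o_k}$ and with spectral radius $\lambda>1$. There are $r$ and $K$, and for every large $N$ a marked star with $N$ vertices and determinant $\delta$, with the following properties. Put $M_i=(I-tA_i)\oplus I$, of size $N$.
\begin{enumerate}
\item The only zero of $\delta$ in $|t|\leq r$ is the simple zero $1/\lambda<r$.
\item For $k>K$, multiplying a framing by $(\gamma_k,1)$ does not change its class.
\item Each $M_i$ has a framing $\varphi_i$ whose class is $X_{A_i}$.
\item Let $z\in K_2(R_K)$ lie in the subgroup generated by the $\gamma_k$ with $2\leq k\leq K$ and $o_k>0$. Then $M_i$ has a framing $\varphi_i^z$ of class $X_{A_i}$ with $\sgn(\varphi_i^z\varphi_i^{-1})=1$ and $\kappa_K(\varphi_i^z\varphi_i^{-1})=z$.
\end{enumerate}
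\end{theorem}
\begin{proof}
\emph{Step 1: a star for each $A_i$.} In the graph $tA_i$, eliminate vertices other than $0$ until each remaining vertex $s\neq0$ has a loop. Expanding an edge into such a vertex makes no entry vanish. So, by finitely many expansions along paths, we can arrange that each such $s$ has an edge from $0$ and an edge to $0$. Let $H_i$ be the graph obtained by deleting $0$. It defines a proper subshift of an irreducible shift, so its entropy is less than $\log\lambda$.

Choose $1<\beta<1/r<\lambda$, with $\beta$ larger than the growth rates of all the $H_i$ and than the moduli of the eigenvalues other than $\lambda$. This gives (1), and $H_i(r)$ has spectral radius less than $1$. Perform Gaussian elimination on $I-H_i$: take the vertices $s\neq0$ in turn, and clear the entries between $s$ and the later vertices. The pivots $1-h_s$ have $h_s(r)<1$. The entries in row and column $0$ can only increase. We obtain a star which is a limit of $A_i$, with all $h_s\neq0$ and $\prod(1-h_s)=\det(I-H_i)$.

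\emph{Step 2: short orbits.} Let $m$ be a large integer. Suppose that some $h_s$ has lowest degree $k<m$ and is not equal to $t^k$. Then split off a loop $t^k$. This lowers by one the exponent of $1-t^k$ in the product expansion of $1-h_s$, so the process stops. Similarly, while $f$ has lowest degree $k<m$, push the $u_s$ until $a$ contains $t^k$ and another loop, and hide $t^k$.

At the end there are exactly $o_k$ satellites with loop series $t^k$, for each $k<m$. The other loop series are divisible by $t^m$, and we call them the \emph{tails} of $A_i$. Each loop of a tail is counted among the orbits of $X_{H_i}$. So, for large $m$, the sum of all the tails of all the $A_i$ has $k$-th coefficient at most $\beta^k$.

Push again, so that $a\equiv f$ modulo $t^{2m}$. For $m\leq k<2m$, the coefficient $a_k$ is then $o_k$ minus the number of orbits of length $k$ in $X_{H_i}$. Since $o_k\sim\lambda^k/k$, it is at least $\lambda^k/2k$ for large $m$.

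\emph{Step 3: matching the satellites.} Hide $b=\lceil\beta^m\rceil t^m$. For large $m$ we have $b(r)<1$ and $\beta^m\geq10$. Moreover
$$\frac{1-t^m}{1-b}\geq\frac12\sum_{j\geq0}\beta^{jm}t^{jm}.$$
By \eqref{hide}, the new coefficient $a_{jm+k}$ is at least $\beta^{jm}\lambda^k/8k$, for $j\geq0$ and $m\leq k<2m$. So for large $m$ we have $a_k\geq3\beta^k$ for all $k\geq m$, and $a_m\geq3r^{-m}$. We now fix $m$.

In the star of $A_i$, hide the tails of all the $A_{i'}$ with $i'\neq i$, one after another. This is possible by \eqref{hide}. Afterwards $a_k\geq2\beta^k$ for $k\geq m$, and $a_m\geq2r^{-m}$. The $q$ stars now have the same list of loop series $h_s$.

\emph{Step 4: the choice of $K$.} Reserve among the loops $a$ a core
$$c=\lceil r^{-m}\rceil t^m+t^{m+1},$$
together with five more loops of length $m$. Two of these will be $\alpha_0$ and $\omega_0$. At the very end, the other three will be subdivided by redirection, giving satellites $1,2,3$ with $u_s=t^{m-1}$, $v_s=t$ and $h_s=0$. Their edges will be their markers.

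These data determine the number $\epsilon_0$ of Proposition \ref{stable}(2), whatever the other satellites turn out to be. The words \eqref{ds} for $\gamma_k$ approximate $\langle t,0\rangle=1$ as $k\to\infty$. By Lemma \ref{small}(3), applied in $\St_3(\OO)$, there is $K\geq m$ such that $\gamma_k\in\W_{\epsilon_0}(\OO)$ for all $k>K$. This gives (2).

\emph{Step 5: the remaining satellites.} Hide one loop $t^k$ for each $m\leq k\leq K$. There is now a satellite with loop series $t^k$ for every $k\leq K$ with $o_k>0$. The number of vertices used so far does not depend on $N$. Turn all but three of the spare vertices into satellites with $h_s=0$, by subdividing long loops at the centre. Then hide $b'=t^m+t^{m+1}$, and hide a second copy of $b'$ by the transposed operation. The bounds of Step 3 allow all this without using the reserved loops.

Every series $u_s/(1-h_s)$ and $v_s/(1-h_s)$ now contains the factor $1/(1-b')$. So its coefficients are positive in all large degrees. Number the satellites so that the $h_s$ agree in the $q$ stars, with $1,2,3$ as the spare vertices. Push all the $u_s$ and $v_s$ until they are divisible by $t^K$. Choose $\ell>2K$ such that all the series just mentioned have positive coefficients in degrees at least $\ell-K$.

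\emph{Step 6: the framings.} Choose integers $0\leq j_s<K$, with $j_s=0$ unless $h_s=t^k$ for some $2\leq k\leq K$. Shrink $(u_s,v_s)$ to $(t^{\ell-j_s},t^{\ell+j_s})$, and then apply the delay at $s$ exactly $j_s$ times. The resulting star has $u_s=v_s=t^\ell$. Its entry $a$ is determined by the other entries and by $\delta$. So this star is independent of $i$ and of the $j_s$.

Finally subdivide the three reserved loops. For the other satellites, take their entrance and exit edges as markers. We obtain one marked star which is a limit of every $A_i$. Taking all $j_s=0$ gives $\varphi_i$ and proves (3).

The shrinkings in this step have entries divisible by $t^K$, so they act trivially on $\Det_K$. By Lemma \ref{delay}, the framing defined by the $j_s$ differs from $\varphi_i$ on $\Det_K$ by the product of the corresponding $\gamma_k^{-j_s}$. Since $\gamma_k^k=1$, every $z$ in (4) arises in this way.

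It remains to check the sign, which we may do before the final subdivision. All the left factors in the shrinkings and delays fix the column vector $e_0$. They therefore preserve the coordinate $\xi_0$ of a row vector $\xi$. A nonzero vector $\xi$ in the left kernel of a star at $t_0$ has $\xi_0\neq0$, because $h_s(t_0)<1$. So the scalar which defines the sign is $1$.
\end{proof}

\section{Applications. Williams' conjecture and full shifts}

\subsection{The number of conjugacy classes}

\begin{theorem}\label{main}
Let $A$ be a primitive matrix over $\Z_+$ with spectral radius greater than $1$, and let $o_k$ be the number of orbits of length $k$ in $X_A$. The primitive matrices shift equivalent to $A$ define at most $\prod_{o_k=0}k$ conjugacy classes of shifts.
\end{theorem}
\begin{proof}
Let $A_1,\dots,A_q$ be such matrices, with $q>\prod_{o_k=0}k$. We show that two of the $X_{A_i}$ are conjugate. Apply Theorem \ref{common}, with $N$ large enough for Lemma \ref{se} and larger than the sizes of the $A_i$. Choose $\chi_i\in\G(R)$ with $\chi_iM_1=M_i$. By \eqref{poly}, $\psi_i=\varphi_i\chi_i$ is a framing of $M_1$ whose class is $X_{A_i}$. We normalize $\sigma_i=\psi_i\varphi_1^{-1}$ in three ways, none of which changes this class.

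First, the matrix $\diag(-1,\dots,-1,\pm1)$ of determinant $1$ commutes with $M_1$. It acts by $-1$ on the left kernel of $M_1(t_0)$. Composing $\chi_i$ with a lift of it in both components if necessary, we get $\sgn(\sigma_i)=1$.

Second, we can multiply $\chi_i$ by $(z,1)$ with $z\in K_2(N,\Z)$. By (K2) and Lemma \ref{generators}, we can thus arrange that $\kappa_K(\sigma_i)$ lies in the subgroup generated by $\gamma_2,\dots,\gamma_K$.

Third, replacing $\varphi_i$ by a suitable $\varphi_i^z$ in the definition of $\psi_i$, we get
$$\kappa_K(\sigma_i)=\prod_{2\leq k\leq K,\ o_k=0}\gamma_k^{\,n_{ik}},\qquad0\leq n_{ik}<k.$$

By the choice of $q$, there are $i\neq i'$ with $\kappa_K(\psi_i\psi_{i'}^{-1})=1$. Let $K'\geq K$ be as in Theorem \ref{torsor}. By Lemma \ref{generators}, the element $\kappa_{K'}(\psi_i\psi_{i'}^{-1})$ is a product of symbols $\gamma_k^{\pm1}$ with $k>K$. By Theorem \ref{common}(2), we can cancel these by modifying $\psi_i$, without changing its class or the sign. Theorem \ref{torsor} now gives $X_{A_i}\cong X_{A_{i'}}$.
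\end{proof}

\begin{cor}\label{williams}
Let $A$ and $B$ be primitive matrices over $\Z_+$, and suppose that $X_A$ has an orbit of every length $k\geq2$. Then $X_A$ and $X_B$ are conjugate if and only if $A$ and $B$ are shift equivalent.
\end{cor}
\begin{proof}
Conjugacy implies shift equivalence \cite{wi}. The converse is Theorem \ref{main}, whose bound is $1$ here.
\end{proof}

The hypothesis holds whenever $A\neq(1)$ has strictly positive entries, since $X_A$ then contains a full $2$-shift. By \cite{kr99}, it cannot simply be dropped. Kim and Roush proved that shift equivalence is decidable \cite{kr88}. So conjugacy is decidable for the shifts in Corollary \ref{williams}.

\subsection{Full shifts}

\begin{theorem}\label{little}
Let $A$ be a square matrix over $\Z_+$ with $\det(I-tA)=1-nt$, where $n\geq1$. Then $X_A$ is conjugate to the full shift on $n$ symbols.
\end{theorem}
\begin{proof}
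Each strongly connected component of the graph which contains a cycle contributes a nonzero eigenvalue. So there is exactly one, and it carries $X_A$. Its matrix is primitive, since otherwise it would have several eigenvalues of modulus $n$. We may therefore assume that $A$ is primitive. If $n=1$, then $X_A$ is a point.

Let $n\geq2$. A power $A^\ell$ has rank one, so $A^\ell=UV$ with an integer column $U$ and an integer row $V$. Then $AU=nU$, $VA=nV$ and $VU=n^\ell$. Thus $A$ is shift equivalent to $(n)$. The full $n$-shift has orbits of every length, and Corollary \ref{williams} applies.
\end{proof}

\begin{cor}
If $X\times Y$ is conjugate to a full shift over $\Z$, then $X$ and $Y$ are conjugate to full shifts. Consequently the factorization of a full shift into direct primes is unique, up to order and conjugacy.
\end{cor}
\begin{proof}
Direct factors of a shift of finite type are shifts of finite type \cite{li,me}. So $X\cong X_A$ and $Y\cong X_B$ for some $A,B$, and $\operatorname{tr}(A^k)\operatorname{tr}(B^k)=n^k$ for all $k\geq1$. Hence $A\otimes B$ has exactly one nonzero eigenvalue, counted with multiplicity. The same is then true of $A$ and of $B$, and these eigenvalues are their traces. Theorem \ref{little} proves the first claim. The second follows from unique factorization of the number of symbols.
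\end{proof}

\end{document}
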